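\documentclass[11pt,letterpaper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,paralist,framed,booktabs,float,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ep}[thm]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
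\newcommand{\cY}{\mathcal Y}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ima}{im}

\begin{document}

\title{Conserved quantities of higher order and free fields:\\ a Coleman--Mandula theorem for classical field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Lagrangian field theories of positive energy in spacetime dimension at least three, with any number of fields, with or without gauge symmetries. We show that such a theory can have a conserved quantity of higher differential order only if it contains a \emph{free field}, that is, a gauge-invariant composite field which obeys a linear equation. The statement is local, and it assumes no symmetry of the background, no analyticity and no scattering theory.

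In some gauge theories the free field appears only after finitely many potentials are adjoined. As an application, general relativity in dimension at least four, minimally coupled to Yang--Mills and scalar fields, has no conserved quantity of higher order.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Symmetries are the standard source of conserved quantities. Ryvkin, Wurzbacher and Zambon \cite{RWZ} showed how this works on a multisymplectic manifold, where a Lie algebra of symmetries with a homotopy co-momentum map produces a family of conserved differential forms. For the multisymplectic manifolds that come from field theory one would like to know the converse. Does a field theory have conserved quantities besides those produced by its ordinary symmetries?\\

A linear theory may have many. If $\Box u=0$, the energy of every derivative of $u$ is conserved. These quantities involve derivatives of arbitrarily high order, so they are not defined on the multisymplectic phase space. In two dimensions the same happens for some nonlinear theories, such as the sine-Gordon model. For interacting fields in higher dimensions, however, conserved forms were found to be scarce from the beginnings of multisymplectic geometry \cite{GS,Ki,HK}. The geometric theory of differential equations has had the same experience with higher symmetries, see \cite[\S 6]{Vi} and the introduction of \cite{BKMV}.

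In quantum field theory this is explained by the theorem of Coleman and Mandula \cite{CM} on the scattering matrix, and for conformal theories by the work of Maldacena and Zhiboedov \cite{MZ}. The classical results in the literature treat particular equations, notably the vacuum Einstein equations \cite{AT} and the Yang--Mills equations \cite{Po} in dimension four, and recently the incompressible Euler equations \cite{Sh}. General linearization criteria such as \cite{ABW} start from a whole family of conservation laws, parametrized by the solutions of a linear equation. We show that a single conserved quantity is enough (see Theorem \ref{thm:main}):\\

{\bf Theorem.} Consider a Lagrangian field theory of positive energy in dimension $n\geq 3$, possibly with gauge symmetries. If it has a conserved quantity of higher order, then locally, after adjoining finitely many potentials, it contains a free field.\\

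Positivity of the energy is a condition on the principal symbol (Definition \ref{def:pos}). It holds for all regularly hyperbolic Lagrangians, and for gravity, Yang--Mills and form fields coupled to scalar matter. There may be several characteristic cones, each with several polarizations. One cannot expect the whole theory to be linear, since a free field can be added to any theory, so the task is to find the free field among the interacting ones. Gravity leaves no room for such a field, and we obtain (see Corollary \ref{cor:gravity}):\\

{\bf Corollary.} In dimension $n\geq4$, general relativity minimally coupled to Yang--Mills and scalar fields has no conserved quantity of higher order.\\

The following table shows what a conserved quantity of higher order implies in the main cases.
\begin{table}[H]
\centering
\begin{tabular}{l|c|l}
\toprule
theory & dimension & conclusion\\
\hline
no gauge symmetry & $n\geq3$ & a local free field\\
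Yang--Mills and scalar fields & $n\geq4$ & a local free field\\
Yang--Mills and scalar fields & $n=3$ & a free field, possibly involving potentials\\
gravity, Yang--Mills and scalar fields & $n\geq4$ & no such quantity exists\\
\bottomrule
\end{tabular}
\end{table}
\noindent Example \ref{ep:dual} shows that the potentials in the third row cannot be avoided. Our results bound the order of conserved quantities. Unlike \cite{AT,Po,Sh}, they do not list those of low order.\\

The proof builds on an idea of Zakharov and Schulman \cite{ZS}: an additional conserved quantity forces the amplitude for resonant waves to vanish, unless the dispersion law is degenerate. We interpret the three-wave amplitude, on an arbitrary background, as an Atiyah class \cite{At} of the module of gauge-invariant linearized observables. Its kernel carries a flat connection, and the free field is obtained by integrating this connection. The main difficulty is to show that the kernel is not zero. The conserved quantity gives information only about leading symbols and only about some polarizations, whereas the kernel is defined by an exact identity. We pass from one to the other with a finiteness theorem, Proposition \ref{prop:polar}.\\

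The definitions and the main theorem are in \S\ref{sec:fields}. In \S\ref{sec:algebra} we study the characteristic cone and the linearized observables, without reference to a conserved quantity. The theorem is proved in \S\ref{sec:proof}, and \S\ref{sec:applications} contains applications and examples.

\section{Conserved quantities in Lagrangian field theory}\label{sec:fields}

We describe our class of theories in \S\ref{subsec:pos} and their conserved quantities in \S\ref{subsec:cons}. The main theorem is stated in \S\ref{subsec:free}. Everything is local and of class $C^\infty$. For the calculus on jet spaces we refer to \cite{Ol,BBH}.

\subsection{Field theories of positive energy}\label{subsec:pos}

Let $L$ be a Lagrangian for fields $u^1,\dots,u^m$ depending on $x^1,\dots,x^n$, where $n\geq3$, and suppose that its Euler--Lagrange expressions $F_1,\dots,F_m$ have order two. We write $D_i$ for the total derivatives. The linearization of a tuple $Q$ of functions on jet space is the matrix of total differential operators
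\[
\ell_Q=\Big(\sum_I \frac{\partial Q^a}{\partial u^b_I}D^I\Big)_{a,b}.
\]
The operator $\ell:=\ell_F$ is self-adjoint. Its principal symbol $P(\xi)$ is a symmetric matrix of quadratic forms. At each point it defines the \emph{symbol module} $E=\RR[\xi]^m/\RR[\xi]^mP$. Recall that $\depth E$ is $n$ minus the projective dimension of $E$.

Let $\cE$ be the space of infinite jets satisfying all the equations $D^IF_a=0$. Functions, forms and open subsets of $\cE$ are understood to come from a finite jet space. For a function $f$ we put $d_Vf=df-\sum_i D_if\,dx^i$. The \emph{contact forms} are the one-forms that vanish on the $D_i$. They are spanned by the forms $D^I\theta^a$, where $\theta^a=d_Vu^a$ and $D_i$ acts by Lie derivative. Those with $|I|\leq j$ span the contact forms \emph{of order at most $j$}, denoted by $\cM_j$.

We make the usual assumption that the equations are regular and formally integrable. Thus $\cE$ is a tower of affine bundles over its second-order part, the functions vanishing on $\cE$ are generated by the $D^IF_a$, and the $\cM_j$ are vector bundles with $\cM_j/\cM_{j-1}=E_j$.

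\begin{framed}
\begin{defi}\label{def:pos}
The theory has \emph{positive energy} if there is an $m\times g$ matrix $R$ of total differential operators, with principal symbol $r(\xi)$, such that $\ell R=0$ on $\cE$ and the following holds at each point of $\cE$.
\begin{compactenum}[(a)]
\item The rank of $r(\xi)$ is constant on $\CC^n\setminus\{0\}$, the \emph{polarization space} $\Pi(\xi)=\ker P(\xi)/\ima r(\xi)$ is zero for generic $\xi$, and $\depth E\geq1$.
\item Let $C\subset\CC^n$ be the \emph{characteristic cone}, the closure of $\{\xi\neq0\mid\Pi(\xi)\neq0\}$. In suitable real linear coordinates $\xi=(\tau,\xi')$, the cone $C$ has no real point $\xi\neq0$ with $\tau=0$, and the real points at which the form $\partial_\tau P(\xi)$ is definite on $\Pi(\xi)$ are Zariski dense in $C$.
\end{compactenum}
\end{defi}
\end{framed}

The operator $R$ generates the gauge transformations and may be zero. The form $\partial_\tau P$ descends to $\Pi(\xi)$ because $Pr=0$. Up to the factor $\tau$, it is the energy density of a wave of high frequency.

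\begin{ep}\label{ep:pos}$ $
\begin{compactenum}[(1)]
\item Suppose that $L$ is regularly hyperbolic \cite{Chr}, that is,
\[
P=\tau^2P_2+2\tau P_1(\xi')-P_0(\xi'),
\]
with $P_2$ and $P_0(\xi')$ positive definite for real $\xi'\neq0$. For such $\xi'$ and $0\neq a\in\ker P$, the equation $\bar a^TPa=0$ forces $\tau$ to be real and non-zero. Hence the real points are dense in $C$. Moreover $\tau\partial_\tau P=P+\tau^2P_2+P_0$ is positive on $\ker P$. So the theory has positive energy, with $R=0$ and $\depth E=n-1$. This covers wave maps with potential and strongly elliptic nonlinear elasticity.
\item Consider Yang--Mills fields with compact gauge group, minimally coupled to scalar fields with a Riemannian target and an invariant potential. The Lorentzian metric may be fixed, or it may be a field with the Einstein--Hilbert Lagrangian. Here $r(\xi)$ is injective for $\xi\neq0$, and $\Pi(\xi)=0$ off the light cone. On the light cone $\Pi(\xi)$ consists of the scalar, transverse and transverse traceless polarizations, and $\partial_\tau P$ is definite on it. The maps $r^T$ and $P$ form a free resolution of $E$, so $\depth E\geq n-2$.
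\item For a $k$-form field with $1\leq k\leq n-2$, the map $P$ and a part of the Koszul complex resolve $E$. The theory has positive energy and $\depth E=n-1-k$.
\end{compactenum}
\end{ep}

\subsection{Conserved quantities and their order}\label{subsec:cons}

The dynamics on $\cE$ is given by the multivector field $Y=D_1\wedge\dots\wedge D_n$. We use the Lie derivative along multivector fields as in \cite[\S2.4]{RWZ}.

\begin{defi}
A \emph{conserved quantity} is an $(n{-}1)$-form $\alpha$ on an open subset of $\cE$ with $\cL_Y\alpha=0$, or equivalently $\iota_Yd\alpha=0$.
\end{defi}

Such a form is closed on every solution. If $L$ is of first order, examples are the Hamiltonian forms of the multisymplectic phase space, and in particular the values of the first component of a co-momentum map.

The horizontal part of a conserved quantity is a current $J$ with $\sum D_iJ^i=0$ on $\cE$. Integrating by parts, we can extend $J$ off $\cE$ so that $\sum D_iJ^i=\sum Q^aF_a$. We call $Q$ a \emph{multiplier}. The Euler operator annihilates divergences, so $\ell Q+\ell_Q^*F=0$. Hence the vector field $v$ with $v(x^i)=0$ and $v(u^a_I)=D^IQ^a$ is tangent to $\cE$. It is the symmetry associated with $\alpha$ by Noether's theorem. Linearizing the last identity and using the symmetry of the second variation of $F$, we obtain
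\begin{equation}\label{eq:noether}
v(\ell)+\ell\,\ell_Q+\ell_Q^*\,\ell=0\qquad\text{on }\cE,
\end{equation}
where $v$ acts on the coefficients of $\ell$. The Lie derivative $\cL_v$ commutes with $d_V$ and with the $D_i$.

\begin{framed}
\begin{defi}\label{def:order}
A contact form $\sum_aB_a\theta^a$, with $B$ a row of total differential operators, is \emph{gauge-invariant} if $BR=0$. A conserved quantity with multiplier $Q$ is \emph{of higher order} at a point of $\cE$ if, for some $j$, there is a gauge-invariant local section $\theta$ of $\cM_j$ such that $\cL_v\theta\notin\cM_{j+1}$ at this point.
\end{defi}
\end{framed}

\begin{remark}\label{rem:order}
If $R=0$, then every contact form is gauge-invariant. Since $\cL_v\theta^a=d_VQ^a$, the condition then says that $Q|_\cE$ depends on derivatives of order at least two. In a gauge theory the order of $Q$ itself has no meaning, since one can add to $Q$ a gauge transformation whose parameter depends on high derivatives of the fields.
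\end{remark}

\subsection{Free fields}\label{subsec:free}

We need a special kind of covering in the sense of \cite{KV}.

\begin{defi}
A \emph{system of potentials} on an open set $O\subset\cE$ consists of a finite-dimensional Lie group $G$ and functions $a_i\colon O\to\mathfrak g$ with $D_ia_j-D_ja_i+[a_i,a_j]=0$. We extend the total derivatives to $O\times G$ by $D_i\mathsf g=\mathsf g\,a_i$, where $\mathsf g$ is the projection to $G$.
\end{defi}

Every solution in $O$ lifts locally to $O\times G$, uniquely up to the action of $G$. For $G=\RR$ we are adjoining a primitive of a one-form that is closed on solutions.

By a \emph{linear system} on an open subset of $\RR^N$ we mean a system $dU=\omega U+\beta$ for a sequence of unknowns $U=(U^1,U^2,\dots)$. Here $\omega$ is a matrix of one-forms with finitely many non-zero entries in each row, $\beta$ is a column of one-forms, and
\begin{equation}\label{eq:compat}
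d\omega=\omega\wedge\omega,\qquad d\beta=\omega\wedge\beta.
\end{equation}
A linear differential equation takes this form when all derivatives that it leaves free are regarded as unknowns.

\begin{framed}
\begin{defi}\label{def:free}
A \emph{free field} on a non-empty open subset of $O\times G$ consists of a map $X$ to $\RR^N$, functions $U^1,U^2,\dots$, and a linear system $(\omega,\beta)$ near the image of $X$, such that
\begin{compactenum}[(a)]
\item the matrix $(D_iX^l)$ has rank $n$,
\item the components $\vartheta^a$ of $dU-(X^*\omega)U-X^*\beta$ are pointwise linearly independent contact forms,
\item for each $a$, the forms $D^I\vartheta^a$ are linearly dependent at every point.
\end{compactenum}
\end{defi}
\end{framed}

\begin{remark}
If $N=n$, then $X$ is a system of coordinates on each solution of the theory, and $U$, as a function of $X$, solves one fixed linear system. The independence in (b) says that this system has infinitely many degrees of freedom and that all of them occur. Condition (c) excludes pure gauge modes, see Lemma \ref{lem:A}. We allow $N>n$ because fields with different characteristic cones may require different changes of the independent variables. Then $U$ solves the linear system along an $n$-dimensional submanifold of $\RR^N$.
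\end{remark}

\begin{thm}\label{thm:main}
Consider a theory of positive energy in dimension $n\geq3$, and a conserved quantity that is of higher order on a non-empty open set $O\subset\cE$. Then there are a non-empty open set $O'\subset O$, a system of potentials on $O'$ with group $G$, and a free field on an open subset of $O'\times G$. Moreover:
\begin{compactenum}[(i)]
\item If $\depth E\geq2$, then $G$ is trivial.
\item If $C$ is irreducible and normal, for instance a light cone, then $N=n$.
\item If $C$ depends only on $x$, then $X=x$.
\item If $\depth E\geq2$, and $C$ is irreducible and depends only on $(x,u)$, then $C$ does not depend on $u$ in $O'$.
\end{compactenum}
\end{thm}

Since $O$ may be replaced by any smaller open set, the union of the sets $O'$ is dense in $O$.

\section{The algebraic structure of linearized observables}\label{sec:algebra}

Throughout this section we fix a theory of positive energy. In \S\ref{subsec:generic} we replace smooth functions by a field. We study the characteristic cone in \S\ref{subsec:res} and the gauge-invariant contact forms in \S\ref{subsec:hull}. The finiteness theorem is proved in \S\ref{subsec:polar}.

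\subsection{Passing to a generic point}\label{subsec:generic}

Choose a maximal filter $\mathfrak F$ of non-empty open subsets of $\cE$ containing a given small open set, and put $K=\varinjlim_{O\in\mathfrak F}C^\infty(O)$. For $f\in C^\infty(O)$, the set $\{f\neq0\}$ and the interior of $\{f=0\}$ have dense union in $O$, so one of them belongs to $\mathfrak F$. Hence $K$ is a field.

It follows that a Boolean combination of polynomial equations in finitely many functions holds in $K$ if and only if it holds at all points of some member of $\mathfrak F$. By Chevalley's theorem, the conditions on complex symbols used below (ranks, depth, reducedness, normality, degrees of components) are of this kind. We may therefore move them between $K$ and the points of $\cE$. From now on $E$, $C$ and the contact forms are taken over $K$.

Let $\cD=K[D_1,\dots,D_n]$ be the ring of total differential operators, $\DD$ its division ring of fractions, and $S=\gr\cD=K[\xi]$. The contact forms constitute the filtered module
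\[
\cM=\cD^m/\cD^m\ell,\qquad\gr\cM=E.
\]
Unmarked tensor products are over $K$, and $D_i$ acts on them by the Leibniz rule.

A filtration of a $\cD$-module $\cY$ is \emph{good} if it is bounded below and $\gr\cY$ is finitely generated. We use the following standard facts \cite[Ch.~2]{Bj}.
\begin{compactenum}[(F1)]
\item Good filtrations induce good filtrations on submodules and quotients. Any two good filtrations differ by a bounded shift, and an exhaustive filtration contained in a good one is good.
\item The support $\Ch\cY$ of $\gr\cY$ does not depend on the good filtration, and the rank of $\gr\cY$ is the dimension of $\DD\otimes_\cD\cY$.
\item The module $\Ext^i_\cD(\cY,\cD)$ has a good filtration whose graded module is a subquotient of $\Ext^i_S(\gr\cY,S)$. In particular it is zero for $i>n$, and for all $i\neq n$ if $\dim_K\cY<\infty$.
\item If a filtered map between modules with filtrations bounded below has injective symbol, then it preserves orders, and the graded module of its cokernel is the cokernel of its symbol.
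\end{compactenum}

\begin{lemma}\label{lem:E}
The cone $C$ is the zero set of a square-free form $p\in S$, all of whose irreducible factors over $\overline K$ have even degree. The torsion submodule of $E$ is annihilated by $p$, and each associated prime of $E$ is zero or generated by a factor of $p$. Away from the origin, $E$ has projective dimension at most one.
\end{lemma}

\begin{proof}
We may argue at a point of $\cE$. Near $\xi\neq0$ choose a constant complement to $\ima r$, and let $P'$ be the restriction of the symmetric form $P$ to it. Then $\det P'\not\equiv0$ and $\ker P'\cong\Pi$, and locally $E$ is the direct sum of $\coker P'$ and a free module. So $C$ is a hypersurface and the last assertion holds. Since $\depth E\geq1$, the origin is not an associated prime, and the assertion on associated primes follows.

Where $\partial_\tau P'$ is definite on $\ker P'$, the matrix $P'^{-1}$ has a simple pole in $\tau$. These points are dense in $C$, so $pP'^{-1}$ is regular and $p$ annihilates the torsion of $E$.

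Each component of $C$ has dense real points, so it has a real equation. This equation has no zero on the connected set $\{\tau=0\}\setminus\{0\}\subset\RR^n$, so its degree is even.
\end{proof}

If $C$ is empty, then $E$ is torsion-free, and the rank count in Lemma \ref{lem:A} below shows that there are no gauge-invariant contact forms. So we assume that $\nu:=\deg p$ is positive.

Let $\cS\subset\cD$ be the set of operators whose symbol is coprime to $p$. If $\Ch\cY$ contains no component of $C$, then each element of $\cY$ is annihilated by an element of $\cS$, as one sees from the symbols of its annihilator. Applying this to $\cD/\cD s$ and $\cD/s\cD$ for $s\in\cS$ shows that $\cS$ is an Ore set. We write $\wh\cY=\cS^{-1}\cY$, and $\wh S$ for the localization of $S$ at the forms coprime to $p$.

\begin{defi}
A filtered module $\cY$ is \emph{clean} if its filtration is separated and each associated prime of $\gr\cY$ is zero or generated by a factor of $p$.
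\end{defi}

The modules $\cD$ and $\cM$ are clean, and so are submodules of clean modules. A clean module $\cY$ embeds in $\wh\cY$. The rule $\ord(s^{-1}y)=\ord y-\ord s$ makes $\wh\cY$ clean, with graded module $\wh S\otimes_S\gr\cY$.

\subsection{Three-wave resonances}\label{subsec:res}

The resonant triples of waves form the variety
\[
W=\{(\xi_1,\xi_2,\xi_3)\in C^3\mid\xi_1+\xi_2+\xi_3=0\}.
\]
By the Lefschetz principle we may work over $\CC$ in the two lemmas of this subsection.

\begin{lemma}\label{lem:cone}
Let $C_1$ and $C_2$ be components of $C$.
\begin{compactenum}[(i)]
\item The vectors tangent to $C_1$ along a given non-empty open subset form a linear space $V(C_1)$ of codimension at least three. In particular, if $H\subset\CC^n$ has codimension at most one, then $\xi\cdot\partial p(\eta)$ does not vanish identically for $(\xi,\eta)\in H\times C_1$.
\item The addition map $C_1\times C_2\to\CC^n$ is dominant.
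\item Each component of $W$ has dimension $2n-3$, and each of its three projections dominates a component of $C$.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $p_1$ be the equation of $C_1$. If $w\cdot\partial p_1$ vanishes on $C_1$, it is zero for reasons of degree. So $V(C_1)$ is the space of translations preserving $p_1$. If it had codimension at most two, $p_1$ would be an irreducible binary form, hence linear. This proves (i).

The fibre of the addition map over $\zeta$ is $C_1\cap(\zeta-C_2)$. It has dimension at most $n-2$ unless $C_1=\zeta-C_2$, which forces $C_1=C_2$ and $\zeta\in V(C_1)$. The preimage of $V(C_1)$ has dimension at most $2n-4$. So an irreducible subvariety of $C_1\times C_2$ of dimension $2n-2$ or $2n-3$ has an image of dimension at least $n$ or $n-1$, respectively. This gives (ii) and then (iii).
\end{proof}

On $\gr(\cY_1\otimes\cY_2)=\gr\cY_1\otimes\gr\cY_2$ we denote by $\xi$ and $\eta$ the variables acting on the two factors. The symbols of $\cD$ act through $\zeta=\xi+\eta$.

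\begin{cor}\label{cor:tf}
A tensor product of two or more clean modules is torsion-free over $\cD$, and its graded module is torsion-free over $S$.
\end{cor}

\begin{proof}
The associated varieties of the graded module are components of products of copies of $C$ and of affine space. The addition map is dominant on each of them by Lemma \ref{lem:cone} (ii).
\end{proof}

The next lemma says that $C$ is non-degenerative in the terminology of \cite{ZS}, even for multivalued functions.

\begin{lemma}\label{lem:res}
Let $k\geq2$, and let $c_1,c_2,c_3\in S[z]$ be monic in $z$ and homogeneous when $z$ has degree $k$. Let $\lambda_1,\lambda_2,\lambda_3$ be algebraic functions on a component $W'$ of $W$ such that $c_i(\xi_i;\lambda_i)=0$ and $\lambda_1+\lambda_2+\lambda_3=0$. Then $\lambda_1=\lambda_2=\lambda_3=0$.
\end{lemma}

\begin{proof}
Let $C_1,C_2,C_3$ be the components dominated by $W'$. Outside a nowhere dense algebraic cone $Z\subset C$, the variety $C$ is smooth and the roots of the $c_i$ are locally holomorphic functions, homogeneous of degree $k$. The smooth points of $W'$ with all $\xi_i\notin Z$ form a connected manifold. We continue the relation $\sum\lambda_i(\xi_i)=0$ analytically along it, and it suffices to show that $\lambda_1$ and $\lambda_2$ vanish near one point.

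We describe points of $W'$ by $(\xi_1,\xi_2)$. If $(w,-w)$ is tangent to $W'$ at $(s\xi_1,\xi_2)$, with $s$ near $1$, then differentiating the relation gives
\begin{equation}\label{eq:fibre}
s^{k-1}\,d\lambda_1(\xi_1)w=d\lambda_2(\xi_2)w.
\end{equation}

\emph{Case 1: $W'$ is invariant under separate rescalings of $\xi_1$ and $\xi_2$.} Then the span of $\xi_1$ and $\xi_2$ lies in $C$. So $GL_2\cdot W'$ is an irreducible subset of $W$, and $W'$ is $GL_2$-invariant. Hence \eqref{eq:fibre} holds with $w=\xi_1$ for all $s$ near $1$. Thus $k\lambda_1=d\lambda_1(\xi_1)\xi_1=0$, and in the same way $\lambda_2=0$.

\emph{Case 2: $W'$ is not invariant.} Being a hypersurface in $C_1\times C_2$, it then dominates $\mathbb PC_1\times\mathbb PC_2$. So a generic point of $W'$ gives three distinct points on a line transversal to $\mathbb PC$.

We claim that all such configurations with $\xi_i\in C_i$ lie in $W'$. This follows if the monodromy group of the transversal line sections of $\mathbb PC$ is the product of the symmetric groups of its components. It suffices to consider lines in a generic plane. The group maps onto each factor by the uniform position theorem \cite[Ch.~III, \S1]{ACGH}. A generic tangent line to one component gives a transposition in its factor and the identity in the others. The conjugates of these transpositions generate the product, which proves the claim.

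If $C_1=C_2=C_3$, this component has degree at least three, hence at least four. Otherwise we renumber so that $C_3$ differs from $C_1$ and $C_2$. In both cases, take a generic tangent line to $\mathbb PC_3$ in a generic plane. It avoids $\mathbb PZ$, is simply tangent at a point $[e_3]$, and meets $\mathbb PC_1$ and $\mathbb PC_2$ transversally at two further distinct points $[e_1]$ and $[e_2]$. Normalize so that $e_1+e_2+e_3=0$. Since $e_2\notin T_{e_1}C_1$, the addition map is a submersion at $(e_1,e_2)$, and $W$ is smooth there.

For generic $(\xi_1,\xi_2)\in C_1\times C_2$ near $(e_1,e_2)$, the equation $p(s\xi_1+\xi_2)=0$ has two distinct roots $s$ near $1$. By the claim, both give points of $W'$. For every $w\in T_{\xi_1}C_1\cap T_{\xi_2}C_2$, Equation \eqref{eq:fibre} holds for both roots, so $d\lambda_1(\xi_1)w=0$. As $\xi_2$ varies, these hyperplanes of $T_{\xi_1}C_1$ do not all coincide, by Lemma \ref{lem:cone} (i). Hence $d\lambda_1=0$, and $\lambda_1=0$ by homogeneity. In the same way $\lambda_2=0$.
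\end{proof}

\subsection{Gauge-invariant forms and their hull}\label{subsec:hull}

Let $\cA$ and $\cI$ be the kernel and the image of the map $\cM\to\cD^g$ given by $R$. Thus $\cA$ is the module of gauge-invariant contact forms. Both modules are clean for the induced filtrations.

\begin{lemma}\label{lem:A}
The module $\cA$ is the torsion submodule of $\cM$, and $p$ annihilates $\gr\cA$. For $i\geq2$ the space $\Ext^i(\cA,\cD)$ is finite-dimensional over $K$. If $\depth E\geq2$, then $\Ext^{n-1}(\cA,\cD)=0$.
\end{lemma}

\begin{proof}
We have $S^mr\subset\gr\cI$, and $r$, $E$ and $\cM$ have the same rank. So $\cI$ has this rank too, and $\cA$ is the torsion submodule. By Lemma \ref{lem:E}, $p$ annihilates $\gr\cA$.

Away from the origin $S^g/S^mr$ is locally free. So there $\gr\cI$ equals $S^mr$ and is locally free. By (F3), $\Ext^i(\cI,\cD)$ is finite-dimensional for $i\geq1$, and by Lemma \ref{lem:E} so is $\Ext^i(\cM,\cD)$ for $i\geq2$. Moreover $\Ext^n(\cI,\cD)=\Ext^{n+1}(\cD^g/\cI,\cD)=0$, and $\Ext^{n-1}(\cM,\cD)=0$ if $\depth E\geq2$. The long exact sequence gives the remaining assertions.
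\end{proof}

Fix an operator $\mathsf p\in\cD$ with symbol $p$. We call a module \emph{standard} if it is the cokernel of a square matrix over $\cD$ whose symbol is $p$ times the identity, for some assignment of orders to the basis vectors. Its graded module is free over $S/(p)$, so it is clean.

\begin{lemma}\label{lem:hull}
There is a module $\cA^+$ with $\cA\subset\cA^+\subset\wh\cA$ and $\dim_K\cA^+/\cA<\infty$, and there is an exact sequence $0\to\cA^+\to\cB\to\cB'$ with $\cB$ and $\cB'$ standard. If $\depth E\geq2$, then $\cA^+=\cA$.
\end{lemma}

\begin{proof}
Write $\cY^\vee=\Ext^1(\cY,\cD)$ and put $\cA^+=\cA^{\vee\vee}$. By Lemma \ref{lem:A} and (F3), the biduality spectral sequence gives an exact sequence
\[
\Ext^n(\Ext^n(\cA,\cD),\cD)\to\cA\to\cA^+\to\Ext^n(\Ext^{n-1}(\cA,\cD),\cD)\to0
\]
with finite-dimensional outer terms. The first map is zero because $\cA$ is clean. The last term is zero if $\depth E\geq2$.

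By (F3), the right module $\cA^\vee$ has a good filtration whose graded module is annihilated by $p$. Choose elements $y_i$ whose symbols generate it. Each $y_i\mathsf p$ is a combination of the $y_j$ of lower order. So $\cA^\vee$ is a quotient of a standard right module. The same argument applies to the kernel, and gives a presentation of $\cA^\vee$ by standard modules. The functor $\vee$ is left exact on torsion modules and takes standard modules to standard modules, so we obtain the required sequence. Finally $\cA^+\subset\cB$ has no $\cS$-torsion, whereas $\cA^+/\cA$ is $\cS$-torsion. Hence $\cA^+\subset\wh\cA$.
\end{proof}

Put $\cM^+=\cM+\cA^+\subset\wh\cM$, so that $\cM^+/\cA^+=\cI$. The induced filtration on $\cM^+$ is clean. It is also good, since it is separated and $\cM^+/\cM$ is finite-dimensional. The new elements will be the contact forms of the potentials, and the next lemma provides their exterior derivatives.

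\begin{lemma}\label{lem:extend}
The map $d_V\colon\cM\to\Lambda^2\cM$ extends to a map $\cM^+\to\Lambda^2\cM^+$ that obeys the Leibniz rule and commutes with the $D_i$. It satisfies $d_V^2=0$, $d_V\cA^+\subset\cM^+\wedge\cA^+$ and $d_V\cA\subset\cM\wedge\cA$.
\end{lemma}

\begin{proof}
Let $\cF=\cM^+/\cM$. We first show that $\Ext^1(\cF,\cY\otimes\cM^+)=0$ whenever $\cY$ is a submodule of $\cY'=\cB$ or of $\cY'=\cD^g$. The elements of $\cS$ act injectively on $(\cY'/\cY)\otimes\cM^+$, as one sees from the terms of highest order in the second factor. So this module receives no non-zero map from $\cF$. The module $\cD\otimes\cM^+$ is free, so $\cY'\otimes\cM^+$ has a free resolution of length at most one. Since $n\geq3$, (F3) gives $\Ext^1(\cF,\cY'\otimes\cM^+)=0$, and the assertion follows. Taking $\cY=\cA^+$ and $\cY=\cI$, we conclude that $\Ext^1(\cF,\Lambda^2\cM^+)=0$.

Make $\cM^+\oplus\Lambda^2\cM^+$ a $\cD$-module by letting $D_i$ act on both summands and putting $f\cdot(\theta,\sigma)=(f\theta,f\sigma+d_Vf\wedge\theta)$. The graph of $d_V|_\cM$ is a submodule. The quotient by it is an extension of $\cF$ by $\Lambda^2\cM^+$, and a splitting of this extension gives the required map.

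The maps $\cF\to\Lambda^3\cM^+$ and $\cA^+\to\Lambda^2\cI$ induced by $d_V^2$ and $d_V$ are $\cD$-linear. They go from torsion modules to torsion-free modules by Corollary \ref{cor:tf}, so they vanish.
\end{proof}

\subsection{Polar parts}\label{subsec:polar}

Let $\cY$ be clean and $\cT=\cY\otimes\cY$. By Corollary \ref{cor:tf}, $\cT$ embeds in $\DD\cT:=\DD\otimes_\cD\cT$, and the order extends by $\ord(b^{-1}t)=\ord t-\ord b$. The graded module of $\DD\cT$ is the localization of $\gr\cT$ at all non-zero forms in $\zeta$. We call
\[
\cP(\cY)=\DD\cT/\cT,
\]
with the quotient filtration, the module of \emph{polar parts}. Since $\cT$ is not finitely generated, it is not clear that a non-zero polar part has a leading term at all. We now prove this for the standard module $\cB$.

\begin{prop}\label{prop:polar}
The induced filtration on a finitely generated submodule $\cG\subset\cP(\cB)$ is good. If $\Ch\cG\subset C$, then $\cG$ is clean, and the map $\cG\to\cP(\wh\cB)$ is injective and preserves orders.
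\end{prop}

\begin{proof}
Let $\cT=\cB\otimes\cB$ and $T=\gr\cT$.

\emph{Step 1. The module $\cT$ is an increasing union of submodules $\cT^s$ such that $\gr\cT^s$ is finitely generated and $T/\gr\cT^s$ is torsion-free over $S$.}

The presentation of the second factor shows that $\cT$ is the cokernel of an endomorphism $\Phi$ of $\cF=\cB\otimes\cD^b$, with symbol $p(\eta)=p(\zeta-\xi)$. Let $B=\cB\otimes K^b\subset\cF$, with its filtration $B_s$. Then
\[
\gr\cF=(\gr B)[\eta]=(\gr B)[\zeta].
\]
Hence $\cF^s:=\cD B_s$ is a filtered free module of finite rank, with graded module $(\gr B)_{\leq s}[\zeta]$, and it contains all elements of $\cF$ of order at most $s$.

The polynomial $p(-\xi)$ annihilates $\gr B$. So for $y\in B_s$ the symbol of $\Phi y$ in degree $s+\nu$ lies in $\gr\cF^{s+\nu-1}$, and therefore $\Phi y\in\cF^{s+\nu-1}$. We obtain a map
\[
\overline\Phi\colon\cF/\cF^s\to\cF/\cF^{s+\nu-1}.
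\]
With respect to the degree in $\gr B$, the leading part of its symbol $\varphi$ is multiplication by $\zeta\cdot\partial p(-\xi)$, which raises this degree by exactly $\nu-1$. By Lemma \ref{lem:cone} (i), this multiplication is injective, and it stays injective modulo any irreducible $h\in K[\zeta]$. The same therefore holds for $\varphi$.

It follows that $\coker\varphi$ is torsion-free. Indeed, if $hy=\varphi(w)$, then $w=hw'$, and so $y=\varphi(w')$. Let $\cT^s$ be the image of $\cF^{s+\nu-1}$ in $\cT$. By (F4), $\gr(\cT/\cT^s)=\coker\varphi$, and $\gr\cT^s$ is the image of $\gr\cF^{s+\nu-1}$ in $T$. This completes Step 1.

\emph{Step 2. The filtration on $\cG$ is good.}

By Step 1, $\DD\cT^s\cap\cT=\cT^s$. So for large $s$ we have $\cG=\cH/\cT^s$ with $\cH\subset\DD\cT^s$ finitely generated. Choose $t_1,\dots,t_l\in\cT^s$ whose symbols are a maximal $S$-independent family. They form a basis of $\DD\cT^s$ by (F2). Taking a common right denominator $c$, we get $\cH\subset\bigoplus\cD c^{-1}t_i$. The latter is a filtered free module, so the filtration on $\cH$ is good.

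Represent a non-zero element of $\cG$ by some $y\in\cH$ of least order. Its symbol is not in $\gr\cT^s$. Since $T/\gr\cT^s$ is torsion-free, it is not in $T$ either. So no element of $y+\cT$ has smaller order than $y$. Thus the filtration induced on $\cG$ is the quotient filtration from $\cH$, which is good.

\emph{Step 3. The case $\Ch\cG\subset C$.}

Now some power $p(\zeta)^e$ annihilates $\gr\cG$, and multiplication by it embeds $\gr\cG$ in $T/p(\zeta)^eT$. This module is free over the complete intersection $K[\xi,\eta]/(p(\xi),p(\eta),p(\zeta)^e)$. Its associated primes are therefore the components of $W$. By Lemma \ref{lem:cone} (iii), applied to the projection to $\zeta$, the module $\cG$ is clean. Applied to the other two projections, the lemma shows that forms in $\xi$ or in $\eta$ coprime to $p$ act injectively. So $\gr\cG\to\gr\cP(\wh\cB)$ is injective, which is the last assertion.
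\end{proof}

\section{Free fields from conserved quantities}\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. We choose the filter $\mathfrak F$ so that it contains a small open subset of $O$ on which a single form $\theta$ is as in Definition \ref{def:order}. In \S\ref{subsec:symbol} and \S\ref{subsec:amp} we use the conserved quantity to find a non-zero module of non-interacting observables. We construct its flat connection in \S\ref{subsec:conn} and integrate it in \S\ref{subsec:int}.

\subsection{The symbol of a conserved quantity}\label{subsec:symbol}

We have $\cL_v(b\theta)=v(b)\theta+b\cL_v\theta$ for $b\in\cD$. Hence $\cL_v$ preserves the torsion submodule $\cA$ and extends to localizations. Let $k$ be the least integer with $\cL_v\cA_j\subset\cA_{j+k}$ for all $j$. By assumption $k\geq2$. So $\cL_v$ induces a non-zero $S$-linear endomorphism $q$ of $\gr\cA$ of degree $k$.

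\begin{prop}\label{prop:notnil}
The endomorphism $q$ is not nilpotent.
\end{prop}

\begin{proof}
For generic constant matrices $\iota$ and $c$ of suitable sizes, with the width of $c$ equal to the rank of $r$, the determinant of $(\iota\mid rc)$ is coprime to $p$. By (F4), the matrix $V=(\iota\mid Rc)$ is then invertible over $\wh\cD$, and it preserves orders after a shift on its last columns. Since $\ell R=0$ and $\ell^*=\ell$,
\[
V^*\ell V=\begin{pmatrix}\ell'&0\\0&0\end{pmatrix},
\]
where $\ell'=\iota^T\ell\iota$ has a symbol $P'$ with $\det P'\neq0$. So $V$ identifies $\wh\cA$ with $\coker\ell'$, and $\gr\wh\cA$ with $\coker P'$.

In the new basis $\cL_v$ acts on rows by $y\mapsto v(y)+y\Lambda$, where $\Lambda=V^{-1}\ell_QV-V^{-1}v(V)$. Equation \eqref{eq:noether} remains true with $V^*\ell V$ and $\Lambda$ in place of $\ell$ and $\ell_Q$. The upper left block of $\Lambda$ can be written as $\Lambda_0+B\ell'$, where $\Lambda_0$ has order $k$ and its symbol is a matrix representing $q$. The upper left block of the equation reads
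\[
v(\ell')+\ell'\Lambda_0+\Lambda_0^*\ell'+\ell'(B+B^*)\ell'=0.
\]
As $\det P'\neq0$, the operator $B+B^*$ has order at most $k-2$. Taking symbols in degree $k+2$, we find a matrix $b$ over $\wh S$ with
\[
P'q+(-1)^kq^TP'+P'bP'=0.
\]

This identity holds at all points of a member of $\mathfrak F$. Fix such a point, and a real $\xi\in C$ as in Definition \ref{def:pos} (b) at which neither $\det(\iota\mid rc)$ nor any denominator vanishes. The identity shows that $q(\xi)$ preserves $\ker P'(\xi)\cong\Pi(\xi)$. Its $\tau$-derivative, restricted to this kernel, shows that $q(\xi)$ is symmetric or skew-symmetric for the definite form $\partial_\tau P'(\xi)$.

If $q$ were nilpotent, it would therefore vanish on $\ker P'(\xi)$ for a dense set of $\xi\in C$. These kernels are dual to the fibres of $\coker P'$, and this module is annihilated by the square-free form $p$. Hence $q$ would vanish on $\gr\wh\cA$, a contradiction.
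\end{proof}

\subsection{The three-wave amplitude}\label{subsec:amp}

Let $\wedge$ denote the map from tensors to forms, and put
\[
\cJ=\{(\theta,t)\in\cA^+\oplus(\cM^+\otimes\cA^+)\mid\wedge t-d_V\theta\in\Lambda^2\cA^+\}.
\]
This is a $\cD$-module, with $D_i$ acting on both entries and $f\cdot(\theta,t)=(f\theta,ft+d_Vf\otimes\theta)$. By Lemma \ref{lem:extend} we have an exact sequence
\[
0\to\cA^+\otimes\cA^+\to\cJ\to\cA^+\to0.
\]
It is the Atiyah sequence of $\cA^+$ in the directions transverse to the gauge orbits. Since $\cA^+$ is a torsion module, $\DD\otimes_\cD\cJ=\DD(\cA^+\otimes\cA^+)$.

\begin{defi}
The \emph{three-wave amplitude} is the map $\rho\colon\cA^+\to\cP(\cA^+)$ induced by $\cJ\to\DD\otimes_\cD\cJ$. We denote its kernel by $\cN$.
\end{defi}

Thus $\theta\in\cN$ if and only if $\theta$ lifts to a torsion element of $\cJ$, and this lift is unique. Example \ref{ep:kg} computes $\rho$ in a simple case.

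The module $\cB/\cA^+$ embeds in $\cB'$, so it is clean. By Corollary \ref{cor:tf}, the quotient $(\cB\otimes\cB)/(\cA^+\otimes\cA^+)$ is torsion-free. Hence $\cP(\cA^+)\to\cP(\cB)$ is injective, and Proposition \ref{prop:polar} applies to $\cG=\cA^+/\cN$. In particular $\cA^+/\cN$ has a clean filtration.

\begin{prop}\label{prop:kernel}
The endomorphism induced by $q$ on $\gr\big(\cA/(\cA\cap\cN)\big)$ is nilpotent. Consequently $\cN\neq0$.
\end{prop}

\begin{proof}
Write $\overline\cA=\cA/(\cA\cap\cN)$. The pairs in $\cJ$ with entries in $\cA$ and $\cM\otimes\cA$ form an extension of $\cA$ by $\cA\otimes\cA$, on which $\cL_v$ acts. So the map $\cA\to\cP(\wh\cA)$ induced by $\rho$ commutes with $\cL_v$.

By Proposition \ref{prop:polar}, the composition $\overline\cA\to\cP(\wh\cA)\to\cP(\wh\cB)$ is injective and induces a good filtration on $\overline\cA$. The second map raises orders by at most a constant. By (F1), the filtration that $\overline\cA$ inherits from $\cP(\wh\cA)$ is therefore good too. Let $\Gamma$ be its graded module.

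Put $T=\gr\wh\cA\otimes\gr\wh\cA$. On $\cP(\wh\cA)$ the operator $\cL_v$ has order at most $k$, with symbol $q_1+q_2$, where $q_1=q\otimes1$ and $q_2=1\otimes q$. Some power $p(\zeta)^e$ annihilates $\Gamma$, so $\Gamma$ embeds in $T/p(\zeta)^eT$. Since $\gr\cA$ and $\Gamma$ are finitely generated over $S$, the Cayley--Hamilton theorem gives monic homogeneous polynomials $c$ and $\chi$ with
\[
c(\xi;q)=0\ \text{ on }\gr\cA,\qquad\chi(\zeta;q_1+q_2)=0\ \text{ on }\Gamma.
\]

Let $\Gamma'\supset\Gamma$ be the kernel of $\chi(\zeta;q_1+q_2)$ on $T/p(\zeta)^eT$. It is a finitely generated module over the commutative Noetherian ring $(\wh S\otimes\wh S)[q_1,q_2]$. Let $\mathfrak P$ be an associated prime of $\Gamma'$. The graded module $\gr\wh\cA$ is a direct sum of shifted copies of the rings $\wh S/(p_i)$, where $p_i$ runs over the factors of $p$. So, as in Step 3 above, the associated primes of $T/p(\zeta)^eT$ are components of $W$, and $\mathfrak P$ lies over one of them.

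We apply Lemma \ref{lem:res} to the residue classes of $q_1$, $q_2$ and $-q_1-q_2$. It gives $q_1+q_2\in\mathfrak P$. As this holds for every $\mathfrak P$, some power $(q_1+q_2)^l$ annihilates $\Gamma$.

Thus $\cL_v^l$ raises the new filtration of $\overline\cA$ by at most $kl-1$, and $\cL_v^{lj}$ raises it by at most $klj-j$. The quotient filtration from $\cA$ differs from the new one by a bounded shift. So $q^{lj}$ vanishes on $\gr\overline\cA$ for large $j$. By Proposition \ref{prop:notnil}, this forces $\cA\cap\cN\neq0$.
\end{proof}

\subsection{The flat connection}\label{subsec:conn}

For $\theta\in\cN$ let $(\theta,\nabla\theta)$ be its torsion lift. By uniqueness, $\nabla$ commutes with the $D_i$ and satisfies $\nabla(f\theta)=d_Vf\otimes\theta+f\nabla\theta$.

\begin{lemma}\label{lem:flat}
We have $\nabla\cN\subset\cM^+\otimes\cN$. The connection $\nabla$ is flat, and $\wedge\nabla\theta=d_V\theta$.
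\end{lemma}

\begin{proof}
The three obstructions are $\cD$-linear maps from $\cN$ to $\cM^+\otimes(\cA^+/\cN)$, to $\Lambda^2\cM^+\otimes\cN$ and to $\Lambda^2\cM^+$. The source is a torsion module, and the targets are torsion-free by Corollary \ref{cor:tf}.
\end{proof}

We give $\cN$ the good filtration induced by $\cM^+$ and put $H=\End_S(\gr\cN)$. Since $\nabla$ commutes with the $D_i$, there is an $l\geq1$ with $\nabla\cN_j\subset\cM^+\otimes\cN_{j+l}$ for all $j$. For any such $l$, the symbol of $\nabla$ is an element $\gamma\in\cM^+\otimes H_l$. The next lemma is a form of Griffiths transversality.

\begin{lemma}\label{lem:trans}
One can take $l=1$. For this value the following holds.
\begin{compactenum}[(i)]
\item If $C$ is irreducible and normal, then $\gamma=\sum_i\mu^i\otimes\xi_i$ with $\mu^i\in\cM^+$.
\item If $C$ depends only on $x$, then $\gamma=0$.
\item If $\cM^+=\cM$, and $C$ is irreducible and depends only on $(x,u)$, then $C$ depends only on $x$.
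\end{compactenum}
\end{lemma}

\begin{proof}
Normalize $p=\sum p_I\xi^I$ so that one coefficient is $1$, and take $\mathsf p=\sum p_ID^I$. Since $p$ annihilates $\gr\cN$, the operator $\mathsf p$ induces an additive map $\pi$ of degree $\nu-1$ on $\gr\cN$. For $f\in S$, the commutator $[\pi,f]$ is multiplication by an element of $S$, the Poisson bracket of $p$ and $f$. So $[\pi,\cdot\,]$ preserves both $H$ and the image of $S$ in $H$.

Write $\gamma=\sum\mu_\alpha\otimes\gamma_\alpha$, where the $\mu_\alpha\in\cM^+$ have linearly independent symbols. For $\theta\in\cN_j$ we expand
\[
\nabla(\mathsf p\theta)=\mathsf p(\nabla\theta)+\sum d_Vp_I\otimes D^I\theta
\]
by the Leibniz rule, modulo $\cM^+\otimes\cN_{j+l+\nu-2}$. This gives the identity
\begin{equation}\label{eq:transport}
\sum_{\alpha,i}D_i\mu_\alpha\otimes(\partial_ip)\gamma_\alpha+\sum_\alpha\mu_\alpha\otimes[\pi,\gamma_\alpha]=
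\begin{cases}-\sum d_Vp_I\otimes\xi^I&\text{if }l=1,\\0&\text{if }l\geq2\end{cases}
\end{equation}
in $\cM^+\otimes H$.

Let $H'\subset H$ be a submodule, stable under $[\pi,\cdot\,]$, such that the associated primes of $H/H'$ are generated by factors of $p$. Suppose that some $\gamma_\alpha$ are not in $H'$, and let $s$ be the largest order of the corresponding $\mu_\alpha$. Modulo $\cM^+_s\otimes H+\cM^+\otimes H'$, the left side of \eqref{eq:transport} is $\xi\cdot\partial p(\eta)$ times a non-zero element of $\gr_s\cM^+\otimes H/H'$. By Lemma \ref{lem:cone} (i) it is not zero. So we reach a contradiction whenever the right side lies in $\cM^+_s\otimes H+\cM^+\otimes H'$.

For $l\geq2$ we take $H'=0$ and obtain $\gamma=0$, so $l$ can be lowered to $1$. The same choice proves (ii), because there the right side vanishes.

For (i) we take $H'=S/(p)$. An element of $H$ that is torsion modulo $H'$ is multiplication by a rational function on $C$. This function preserves the finitely generated module $\gr\cN$, so it is integral, and it lies in $H'$ by normality. Thus $H'$ is admissible, and all $\gamma_\alpha$ are linear forms.

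In (iii) we have $d_Vp_I\in\cM_0$, while non-zero elements of $\cM$ have order $s\geq0$. Taking $H'=0$ gives $\gamma=0$. Then \eqref{eq:transport} shows that $\sum d_Vp_I\otimes\xi^I$ is a multiple of $p$. By the normalization it is zero.
\end{proof}

\subsection{Integration}\label{subsec:int}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first return from $K$ to smooth functions. The modules $\cN$, $\cM^+$ and $\cM^+/\cN$ have finite Gr\"obner presentations compatible with their filtrations, with leading coefficients $1$. These presentations and their reduction identities involve finitely many functions, so they are valid on a single member $O'$ of $\mathfrak F$. There the standard monomials are bases, and all the $\cN_j$ are vector subbundles of $\cM^+$. The maps $d_V$ and $\nabla$ are determined on finitely many generators, and the identities proved above need only be checked on these. So we may assume that they all hold on $O'$. From now on we shrink $O'$ freely.

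\emph{The potentials.} Choose $\kappa^1,\dots,\kappa^c\in\cM^+$ giving a basis of $\cM^+/\cM$. By Lemma \ref{lem:extend}, the operator $d=d_V+\sum dx^i\wedge D_i$ is a differential on the exterior algebra generated by the $dx^i$ and $\cM^+$. The expressions for the $d\kappa^\alpha$ involve only the $\kappa^\alpha$ and forms on a finite-order part $O^j$ of $O'$. So $\Omega^\bullet(O^j)\otimes\Lambda(\kappa^1,\dots,\kappa^c)$ is a differential algebra extending the de Rham algebra. It is thus the Chevalley--Eilenberg algebra of a transitive Lie algebroid on $O^j$.

Over a ball, a transitive Lie algebroid is isomorphic to a trivial one, $TO^j\oplus\mathfrak g$ \cite[\S8.2]{Ma}. This identifies our algebra with the left-invariant forms on $O^j\times G$. Define $a_i$ by $\mathsf g^{-1}d\mathsf g\equiv\sum a_idx^i$ modulo $\cM^+$. The ideal generated by $\cM^+$ is closed under $d$, so $(G,a_i)$ is a system of potentials, and $\cM^+$ spans the contact forms on $O'\times G$. If $\depth E\geq2$, then $c=0$ by Lemma \ref{lem:hull}. This proves (i).

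\emph{The map $X$.} By Lemma \ref{lem:flat}, $\widetilde\nabla=\nabla+\sum dx^i\otimes D_i$ is a flat connection on the bundle $\cN$ over $O'\times G$, and $\wedge\widetilde\nabla\theta=d\theta$. By Lemma \ref{lem:trans} it raises the filtration by at most one. Write its symbol as
\[
\gamma+\sum_idx^i\otimes\xi_i=\sum_{l=1}^N\alpha^l\otimes h_l,
\]
with pointwise independent one-forms $\alpha^l$ and pointwise independent $h_l\in H_1$.

A vector field $w$ is annihilated by the $\alpha^l$ if and only if $\widetilde\nabla_w$ preserves every $\cN_j$. By flatness, these vector fields are closed under brackets. The $\alpha^l$ are defined on a finite-dimensional manifold, so the Frobenius theorem gives functions $X^1,\dots,X^N$ whose differentials have the same span as the $\alpha^l$. The symbol takes the value $\xi_i$ on $D_i$, and the $\xi_i$ are independent in $H$ because $p$ has no linear factor. Hence $(D_iX^l)$ has rank $n$. Assertions (ii), (iii) and (iv) now follow from the three parts of Lemma \ref{lem:trans}.

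\emph{The functions $U^a$.} Restrict to the preimage of a coordinate box in which $X$ is a coordinate projection. At every finite jet order the fibres of $X$ are then contractible. Along these fibres, $\widetilde\nabla$ is a flat connection on each of the bundles $\cN_j$, which have finite rank. So $\cN$ has a frame $\vartheta=(\vartheta^1,\vartheta^2,\dots)$, adapted to the filtration, that is parallel along the fibres. The frame is infinite, because $\cN$ is clean and non-zero by Proposition \ref{prop:kernel}.

We have $\widetilde\nabla\vartheta=\omega\otimes\vartheta$, where the entries of $\omega$ are combinations of the $dX^l$. Flatness gives $d\omega=\omega\wedge\omega$, and this shows that $\omega$ is pulled back from $\RR^N$. Furthermore $d\vartheta=\omega\wedge\vartheta$, so each $\vartheta^a$ is closed along the fibres. Let $U^a$ be a fibrewise primitive. The entries of
\[
\beta=dU-\omega U-\vartheta
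\]
are combinations of the $dX^l$, and $d\beta=\omega\wedge\beta$. So $\beta$ is pulled back from $\RR^N$ as well. We have obtained \eqref{eq:compat} and condition (b) of Definition \ref{def:free}. Condition (c) holds because the rank of $\cN_j$ is $O(j^{n-1})$, whereas the number of operators $D^I$ with $|I|\leq j$ grows like $j^n$.
\end{proof}

\section{Applications and examples}\label{sec:applications}

In \S\ref{subsec:none} we describe theories without conserved quantities of higher order. In \S\ref{subsec:dual} we give the example announced in the introduction.

\subsection{Interacting theories}\label{subsec:none}

Without gauge symmetries, the theorem says that the multisymplectic phase space suffices to describe the multipliers of an interacting theory.

\begin{cor}
Let $L$ be a regularly hyperbolic first-order Lagrangian in dimension $n\geq3$, with any number of fields. If no open subset of $\cE$ carries a free field, then the multiplier of every conserved quantity is locally a function of $(x,u,\partial u)$ on $\cE$.
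\end{cor}

\begin{proof}
By Example \ref{ep:pos} (1), $\depth E=n-1\geq2$. Apply Theorem \ref{thm:main} (i) and Remark \ref{rem:order}.
\end{proof}

\begin{cor}\label{cor:gravity}
Let $n\geq4$. Consider general relativity with any cosmological constant, minimally coupled to Yang--Mills and scalar fields as in Example \ref{ep:pos} (2). No conserved quantity of this theory is of higher order at any point.
\end{cor}

\begin{proof}
Here $\depth E\geq n-2\geq2$. The cone $C$ is the light cone of the metric, which is one of the undifferentiated fields. On no open set is this cone independent of the metric. So a conserved quantity of higher order would contradict Theorem \ref{thm:main} (iv).
\end{proof}

On a fixed background one can instead compute the amplitude.

\begin{ep}\label{ep:kg}
Consider the system $\Box u^a+\partial_aV(u)=0$ on a Lorentzian manifold. Here $\cA^+=\cM$. Applying $\ell$ to the lifts $(\theta^a,0)\in\cJ$ gives the tensors
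\[
t_a=\sum_{b,c}\partial_a\partial_b\partial_cV\;\theta^b\otimes\theta^c.
\]
Hence $\rho(\sum B_a\theta^a)$ is the polar part of $B\ell^{-1}t$.

Suppose that it vanishes, and let $b$ be the symbol of $B$. Then $\sum_ab_a(\zeta)\,\partial_a\partial_b\partial_cV$ vanishes on $W$, and therefore on $C$. If the cubic form $V'''(u)$ has trivial kernel for a dense set of $u$, it follows that $p$ divides $b$, so that the order of $B$ can be lowered. Thus $\cN=0$, and by Proposition \ref{prop:kernel} there is no conserved quantity of higher order. This applies to $V=|u|^4$ for any number of fields.
\end{ep}

\subsection{A free field that requires a potential}\label{subsec:dual}

The following example uses the familiar duality between a vector field and a scalar in three dimensions. It shows that Theorem \ref{thm:main} (i) fails if the hypothesis on the depth is dropped.

\begin{ep}\label{ep:dual}
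On Minkowski space of signature $(+,-,-)$ take a positive scalar $\varrho$ and a one-form $A$. Put $B=*dA$ and
\[
L=\tfrac12\langle d\varrho,d\varrho\rangle-\tfrac12\varrho^{-2}\langle B,B\rangle.
\]
This theory has positive energy and $\depth E=1$. Its equations are $d(\varrho^{-2}B)=0$ and $\Box\varrho=\varrho^{-3}\langle B,B\rangle$. Adjoin a potential $\chi$ with $d\chi=\varrho^{-2}B$. Then $\psi=\varrho e^{i\chi}$ satisfies $\Box\psi=0$.

The energy current of $\partial^I\psi$ involves only derivatives of $\chi$, so it is a conserved quantity of the original theory. The $\varrho$-component of its multiplier is $\pm\operatorname{Re}(e^{-i\chi}\partial_t\partial^{2I}\psi)$. Since $d_V\varrho$ is gauge-invariant, this quantity is of higher order for $|I|\geq1$.

There is, however, no free field that avoids $\chi$. The torsion contact forms on $\cE\times\RR$ are spanned by the $d_V\psi_I$ and their conjugates, because the quotient by these is the torsion-free module of pure gauge variations of $A$. Declaring these forms parallel defines a connection $\nabla$ that commutes with the $D_i$. A free field on $\cE$ would span a submodule of the torsion forms, with a second such connection given by $\omega$. The difference of the two connections is $\cD$-linear, so it is zero by Corollary \ref{cor:tf}.

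The forms $\vartheta^a$ and $\omega$ do not involve $\chi$. Hence both $\nabla_{\partial_\chi}$ and $\cL_{\partial_\chi}$ annihilate $\vartheta^a$. But $\cL_{\partial_\chi}-\nabla_{\partial_\chi}$ multiplies $d_V\psi_I$ by $i$ and its conjugate by $-i$, so it is invertible. Thus $\vartheta^a=0$, a contradiction.
\end{ep}

\begin{remark}
Definiteness of the energy is what excludes nilpotent symbols in Proposition \ref{prop:notnil}. The nonlinear Lagrangian systems of \cite{BKMV} have indefinite energy, and they possess third-order symmetries with nilpotent symbol. Our method says nothing about such symmetries.
\end{remark}

\end{document}
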